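\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremnn}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title{A Sharp Vanishing Theorem for Asymptotic Syzygies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

The aim of this paper is to determine exactly where each row of the Betti table of a Veronese embedding of large degree ends. We show that the upper bound in the nonvanishing theorem of Ein, Erman and Lazarsfeld \cite{EEL} is optimal, and that the corresponding vanishing holds on every arithmetically Cohen-Macaulay scheme. We work over $\CC$, and the results follow over any field of characteristic zero.

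Let $X$ be an arithmetically Cohen-Macaulay subscheme of projective space, of dimension $n$ and with coordinate ring $R$, and put $r_d=\dim R_d$. The space $K_{p,q}(X,b;d)$ of $p^{\text{th}}$ syzygies of weight $q$ of $\OO_X(b)$ with respect to $\OO_X(d)$ is the cohomology of
\[
\Lambda^{p+1}R_d\otimes R_{(q-1)d+b}\lra \Lambda^{p}R_d\otimes R_{qd+b}\lra \Lambda^{p-1}R_d\otimes R_{(q+1)d+b}.
\]
For $X=\PP^n$ we write $K_{p,q}(n,b;d)$. Fix $b\ge 0$ and $q\in[0,n]$. By \cite{EL1} and \cite{EEL}, if $d$ is large then $K_{p,q}(n,b;d)\neq 0$ whenever
\begin{equation}\label{range}
\binom{d+q}{q}-\binom{d-b-1}{q}-q\ \le\ p\ \le\ \binom{d+n}{n}-\binom{d+n-q}{n-q}+\binom{n+b}{n-q}-q-1 .
\end{equation}
Both papers conjecture that the groups vanish outside this range, and both single out the case $d\gg0$; see \cite[Conjecture 7.5, Problem 7.7]{EL1}. The conjecture is known for $q=0$ and $q=n$ \cite[Remark 6.5]{EL1}, and for $n=2$, $b=0$ (see \cite{Ke}). Park \cite{Pa} proved vanishing for $p\le cd^{q-1}$ and for $p\ge r_d-cd^{n-q}$, with a small constant $c>0$. For $q=1$ and $b=0$, Kemeny \cite{Ke} came within $O(d^{n-2})$ of the upper bound.

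We prove:

\begin{theoremnn}
Fix $X$, $b\ge0$ and $q\in[0,n]$. If $d\gg0$, then $K_{p,q}(X,b;d)=0$ for
\[
p\ >\ r_d-\binom{d+n-q}{n-q}+\binom{n+b}{n-q}-q-1 .
\]
In particular, for every $n$, $b$ and $q$, the upper bound in \eqref{range} is exact when $d\gg 0$.
\end{theoremnn}

\noindent A more precise statement, Theorem \ref{acm}, also gives the exact end of the $q^{\text{th}}$ row for many Gorenstein varieties containing a linear space of dimension $n-q$. We do not treat the lower bound in \eqref{range}, and we do not estimate how large $d$ must be; see Remark \ref{limits}.

To explain the method, put $k=n-q$ and $\beta=b+q$. By duality one is reduced to proving that
\[
H^{k+1}\big(M_d^{\otimes p}(-k-1-\beta)\big)=0\quad\text{for}\quad p\le\binom{d+k}{k}-\binom{\beta+k}{k} \tag{*}
\]
on a large projective space, where $M_d$ is the kernel bundle of $\OO(d)$. For forms in only $k+1$ variables, the analogous statement is an easy count. A dual class then assigns to $p$ forms of degree $d$ a form of degree $\beta$ vanishing at their common zeros. Starting from $\binom{d+k}{k}$ general points, one can choose the $p$ forms so that each vanishes at all of the points but one, and too many common zeros remain.

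The work lies in reducing to $k+1$ variables. We think of the $p$ tensor factors as $p$ moving points. By taking residues along nearly $d$ general hyperplanes and applying the Cayley-Bacharach theorem, we show that almost all of these points lie on a $k$-plane, up to nilpotents. The other points can be removed. This lowers the degree of some of the remaining factors, but the count above tolerates that loss, and so it still gives the exact bound.

\numberwithin{equation}{section}

\section{Vanishing Results for $\PP^n$}

In this section we prove (*), postponing one proposition to \S2.

Let $V$ be a vector space of dimension $n+1$, and put $S=\Sym V$ and $\PP=\PP^n$. Fix $k\ge1$ and $\beta\ge0$, and write
\[
m=k+1,\qquad b=-m-\beta,\qquad N=\binom{d+k}{k}.
\]

\begin{theorem}\label{main}
If $d\gg0$, then $K_{p,m}(n,b;d)=0$ for $p+m\le N-\binom{\beta+k}{k}$.
\end{theorem}

We will work with tensor products rather than exterior powers. Given positive integers $\dd=(d_i)_{i\in I}$, put $S_\dd=\bigotimes S_{d_i}$ and $M_\dd=\bigotimes M_{d_i}$. The tensor product of the complexes $[S_{d_i}\otimes\OO\to\OO(d_i)]$ resolves $M_\dd$. Twisting by $\OO(t)$ and taking sections gives a complex with terms
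\[
C^r(\dd,t)\ =\ \bigoplus_{|A|=r}\ S_{t+\sum_{i\in A}d_i}\otimes\bigotimes_{i\notin A}S_{d_i},
\]
whose cohomology we call $H^r(\dd,t)$. We regard the first factor as forms in a point $x$, and $S_{d_i}$ as forms in a point $y_i$. The differential is a signed sum of the substitutions $y_i=x$.

If $t\ge-n$ or $r<n$, then $H^r(\dd,t)=H^r(\PP,M_\dd(t))$. If all $d_i=d$ and $|I|=p+r$, then $K_{p,r}(n,t;d)$ is the sign component of $H^r(\dd,t)$. The complex formed from a subspace of $V$ is a direct summand, so we may enlarge $n$. \emph{We assume from now on that $n>m+\beta$.} Constants may depend on $n,k,\beta$ but never on $d$, and all asymptotic notation refers to $d\to\infty$.

\begin{definition}
A \emph{class} of type $(\dd,t)$ is a linear functional $\phi$ on $H^m(\dd,t)$. A multihomogeneous polynomial $P$ in $x$ and the $y_i$ acts by multiplication on the complexes, and we write $P\phi$ for the class $z\mapsto\phi(Pz)$, which has smaller degrees. We call $\phi$ \emph{admissible} if $|I|\le N$ and $d-d^{2/3}\le d_i\le d$ for all $i$. Unless stated otherwise, $t=b$.
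\end{definition}

We begin with some rough estimates. The proof of the first is Park's argument \cite{Pa}, applied to tensor products.

\begin{lemma}\label{rough}
\textup{(i)} If $r\ge1$, all $d_i\ge d'\geq 1$, and $t\ge n^r|I|/d'^{\,r-1}$, then $H^s(M_\dd(t))=0$ for $s\ge r$.

\textup{(ii)} If $d\gg0$, $|I|\le N$, all $d_i\ge d/3$ and $t\ge-n$, then $H^s(\dd,t)=0$ for $s>m$.

\textup{(iii)} If moreover all $d_i\ge d/2$, then $S_{\mathbf e}\otimes H^m(\dd,t)\to H^m(\dd+\mathbf e,t)$ is surjective for all $\mathbf e\ge0$. When $t\ge-m$, so is $S_1\otimes H^m(\dd,t)\to H^m(\dd,t+1)$.
\end{lemma}

\begin{proof}
For (i) we may pull back along the quotient map $(\PP^1)^n\to\PP^n$. Then $S_e=\Sym^nH^0(\PP^1,\OO(e))$, and evaluation is the composition of contractions at the $n^{\text{th}},\dots,1^{\text{st}}$ points. The kernel bundle on $\PP^1$ is a sum of copies of $\OO(-1)$. Hence the pullback of $M_e$ is filtered by line bundles $\OO(0,\dots,0,-j,e,\dots,e)$, with $-j$ in position $j$.

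Consider a resulting graded piece of $M_\dd(t)$, having $s_j$ factors of type $j$. Its $j^{\text{th}}$ degree is at least $t-ns_j+d'(s_1+\dots+s_{j-1})$. If it has cohomology in degree $\ge r$, then $r$ of its degrees are negative. The corresponding $s_j$ exceed $t/n,\ td'/n^2,\dots,td'^{\,r-1}/n^r$ respectively, which is impossible.

For (ii), let $\dd'$ be obtained by omitting $d_i$, and consider the exact sequence
\begin{equation}\label{les}
H^{s-1}(\dd',t+d_i)\to H^s(\dd,t)\xrightarrow{\ \pi_i\ }S_{d_i}\otimes H^s(\dd',t)\to H^s(\dd',t+d_i).
\end{equation}
By (i), $\pi_i$ is injective for $s>m$, and (ii) follows by induction on $|I|$. Note also that $\pi_i$ is surjective for $s=m$.

The ideal of a point has a linear resolution, so the Koszul complex
\[
\cdots\to\Lambda^2V\otimes M_{e-1}\to V\otimes M_e\to M_{e+1}\to0
\]
is exact for $e>n$. Together with (ii) this gives the first part of (iii), one degree at a time. The second part follows in the same way from the Koszul resolution of $\OO(t+1)$.
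\end{proof}

Next comes the count mentioned in the Introduction. It is modeled on Green's vanishing theorem \cite[(3.a.1)]{Gr}.

\begin{lemma}\label{count}
Suppose that $I=\{1,\dots,p\}$ and $\binom{d_j+k}{k}\ge j+\binom{\beta+k}{k}$ for all $j$. Then the complex $C^\bullet(\dd,b)$ formed from a space of dimension $m$ has no cohomology in degree $m$.
\end{lemma}

\begin{proof}
On $\PP^k$ put $\mathcal G=(S_\dd\otimes\OO)/M_\dd$. Since all $d_j>\beta$, the cohomology in question is $H^k(\mathcal G(b))$, which is dual to $H^0(\mathcal G^*(\beta))$. An element of the latter is a multilinear map $\Psi(f_1,\dots,f_p)$ with values in $S_\beta$, whose value vanishes at every common zero of the $f_j$.

Suppose $\Psi\ne0$, and take $p+\binom{\beta+k}{k}$ general points. They impose independent conditions on $S_{d_p}$, so $S_{d_p}$ is spanned by forms vanishing at all but one of them. Fix such an $f_p$ with $\Psi(\,\cdot\,,f_p)\neq0$, and discard the exceptional point. Continue with $f_{p-1},\dots,f_1$. We obtain a nonzero form of degree $\beta$ through $\binom{\beta+k}{k}$ general points, a contradiction.
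\end{proof}

We now introduce residues. Let $Y\subseteq\PP$ be cut out by a regular sequence $F_1,\dots,F_r$ of total degree $\nu$. Let $h=(h_i)_{i\in I}$ be forms, and put $d_i^h=d_i-\deg h_i$. Let $A\subseteq I$ contain every $i$ with $h_i\notin I_Y$. For $i\notin A$, the multiples of $h_i$ are sections of $M_{d_i}|_Y$. Multiplication by $h$, followed by the connecting map of the Koszul complex, therefore gives
\[
\rho_{Y,h}:\ H^{m-r}\Big(Y,\bigotimes_{i\in A}M_{d^h_i}(b+\nu)\Big)\otimes\bigotimes_{i\notin A}S_{d^h_i}\lra H^m(\dd,b).
\]
Write $W(Y,h)$ for its image when $A$ is as small as possible.

Put $T=\{1,\dots,\lfloor d-2d^{2/3}\rfloor\}$. Fix linear forms $\ell_l$, $l\in T$, whose coefficients are algebraically independent over $\mathbf Q$.

\begin{lemma}\label{residue}
There are constants $\nu_1,\dots,\nu_m$ and $C$ with the following property. If $d\gg0$ and $\phi\ne0$ is admissible, then there are forms $F_a$ of degree $\nu_a$ and nonempty sets $\sigma_i\subseteq\{1,\dots,m\}$ such that:

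\textup{(i)} for every $\sigma\subseteq\{1,\dots,m\}$, at most $Cd^{k-|\sigma|}$ of the $\sigma_i$ are disjoint from $\sigma$;

\textup{(ii)} $\phi$ is nonzero on $W(Y_r,h)$ for $0\le r\le m$, where $Y_r=V(F_1,\dots,F_r)$ and $h_i=\prod_{a\in\sigma_i}F_a$.

\noindent The $F_a$ can be taken to be powers of distinct $\ell_l$. They can also be taken to be products of disjoint sets of the $\ell_l$.
\end{lemma}

\begin{proof}
For each $a$ take a family of $\lfloor d/(4m(n+1)\nu_a)\rfloor$ forms of degree $\nu_a$ of the desired kind, with no $\ell_l$ used in two forms. Within one family, the products of all but $n$ members have no common zero. They therefore generate all forms of degree $\ge d/4m$. By Lemma \ref{rough}(iii), $\phi$ stays nonzero after multiplying, in each variable $y_i$, by a suitable such product from each family.

Choose $F_a$ at random from the $a^{\text{th}}$ family, and let $\sigma_i$ record which $F_a$ divide the multiplier of $y_i$. By Markov's inequality there is a choice for which each count in (i) is at most $C'd^{k-|\sigma|}\prod_{a\in\sigma}\nu_a$, with $C'$ depending only on $n$ and $k$. Taking $|\sigma|=m$ shows that the $\sigma_i$ are nonempty. Also (ii) holds for $r=0$.

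Let $r<m$, and let $E_r$ be the tensor product of those $M_{d^h_i}$ with $h_i\notin I_{Y_r}$. The restriction sequence for $Y_{r+1}\subseteq Y_r$ shows that $W(Y_r,h)\subseteq W(Y_{r+1},h)$ provided that
\[
H^{m-r}\big(Y_r,E_r(b+\nu_1+\dots+\nu_{r+1})\big)=0 .
\]
By the Koszul resolution of $\OO_{Y_r}$ and Lemma \ref{rough}(i), this holds if $b+\nu_{r+1}\ge(2n)^mC'\nu_1\cdots\nu_r$. We choose the $\nu_a$ recursively to satisfy these inequalities.
\end{proof}

\begin{definition}
An index $i$ is \emph{free} for $\phi$ if $\phi$ vanishes on the kernel of the map $\pi_i$ in \eqref{les}. If $A$ is a set of $r$ of the variables $x,y_i$, a \emph{minor on $A$} is a determinant $\det(u_a(\zeta))_{a\le r,\,\zeta\in A}$ with $u_a\in V$.
\end{definition}

The key fact, proved in \S2, is the following.

\begin{proposition}\label{key}
There is a constant $\kappa$ such that the following hold for every $\delta>0$, all $d\gg0$ and every nonzero admissible class $\phi$.

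\textup{(i)} At least $(1-\delta)N$ indices are not free for $\phi$.

\textup{(ii)} Assume that all $d_i=d$. Let $g_1,\dots,g_\tau\subseteq I$ be disjoint sets of size $m+1$, with $\tau\ge\delta N$, and let $D_j$ be a product of $\kappa$ minors on $g_j$. Then $D_1\cdots D_\tau\,\phi=0$.
\end{proposition}

We will use two formal properties of free indices.

\smallskip
\noindent\emph{Exchange.} Let $P(\zeta)$ be linear in $\zeta$, with coefficients depending on the $y_j$ for $j\ne i$. Then $i$ is free for $P(x)\phi$ if and only if it is free for $P(y_i)\phi$. Indeed, $\ker\pi_i$ is represented by cocycles in the subcomplex of terms with $i\in A$. This subcomplex is the same for the two types, and on it $y_i=x$.

\smallskip
\noindent\emph{Removal.} If $i$ is free for an admissible $\phi\ne0$, then $\phi$ factors uniquely through the surjection $\pi_i$. Contracting with a suitable element of $S_{d_i}$ gives a nonzero class $\phi'$ on $I\setminus\{i\}$. If a minor not involving $y_i$ kills $\phi$, then it kills $\phi'$, because $\pi_i$ is surjective for the smaller degrees as well.

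\begin{proof}[Proof of Theorem \ref{main}]
Take $n>m+\beta+1$, so that Proposition \ref{key} also applies with $b-1$ in place of $b$. Suppose that $\phi\neq0$ is a class with all $d_i=d$ and $|I|\le N-\binom{\beta+k}{k}$. We will modify $\phi$ by multiplications and removals, keeping it nonzero. Each $d_i$ will drop by $O(\sqrt d)$, so all classes are admissible. By Proposition \ref{key}(i) we always have $|I|=N-o(N)$, so only $o(N)$ removals can occur. We say that $\phi$ has \emph{rank $\le r$ on $U\subseteq I$} if it is killed by all minors on $(r+1)$-element subsets of $U$.

\smallskip
\emph{Step 1: we arrange that $\phi$ has rank $\le m$ on a large set.} Multiply $\phi$ by products $D_j$ as in Proposition \ref{key}(ii), on disjoint sets, for as long as it stays nonzero. This involves $o(N)$ indices. Among the others choose a set $U$ of size $\lfloor N/2\rfloor$, and call the rest \emph{protected}. A protected index will keep $d_i=d$ unless it is removed. For every $g\subseteq U$ of size $m+1$, any product of $\kappa$ minors on $g$ now kills $\phi$.

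We claim that any product of $s\ge(n+1)(m+1)\kappa N$ minors of size $m+1$ on subsets of $U$ kills $\phi$. By the straightening law \cite{DEP}, such a product is a combination of standard monomials of the same degree with at most $s$ factors. In each of them at least $s/(n+1)$ factors have size $\ge m+1$. The first $m+1$ column indices of these factors form a chain in $U^{m+1}$, so they take at most $(m+1)N$ values. Some set $g$ thus occurs $\kappa$ times, and the claim follows by Laplace expansion.

Multiply $\phi$ by minors of size $m+1$ on subsets of $U$ for as long as it stays nonzero, using each index at most $\sqrt d$ times. By the claim there are $O(N)$ factors, so $o(N)$ indices reach the limit. Delete these from $U$. Then $\phi$ has rank $\le m$ on $U$.

\smallskip
\emph{Step 2: we extend the rank condition to all the variables.} Suppose that $\phi$ has rank $\le r$ on $U$, where $r\le m$ and $|U|=N/2-o(N)$. Then $r\ge1$ by Lemma \ref{rough}(iii). Let $A\subseteq U$ have size $r$, and let $\Delta(\zeta)$ be a minor on $A\cup\{\zeta\}$. We have $\Delta(y_i)\phi=0$ for $i\in U\setminus A$, so by exchange all these $i$ are free for $\Delta(x)\phi$. Proposition \ref{key}(i) gives $\Delta(x)\phi=0$.

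If $\Delta(y_i)\phi\ne0$ for some $i\notin U$, then by exchange again $i$ is free for this class. Replace $\phi$ by it, remove $i$, and delete $A$ from $U$. The rank condition on $U$ persists. After $o(N)$ repetitions we reach a class such that
\begin{equation}\label{cramer}
\Delta(\zeta)\phi=0\quad\text{for all such $A$ and $\Delta$, and every variable $\zeta$, including $x$.}
\end{equation}

Put $\nu=\max\nu_a$ and $L=2\nu N$. Try to multiply $\phi$ by $L+1$ minors of size $r$ on subsets of $U$, using each index at most $\sqrt d$ times. If this is impossible, then a maximal nonzero product has rank $\le r-1$ on all but $o(N)$ elements of $U$, and we repeat Step 2 with $r-1$. So for some $r\geq 1$ we have \eqref{cramer} and $\Delta_0\Delta_1\cdots\Delta_L\phi\ne0$, where $\Delta_j$ is a minor on an $r$-element set $A_j\subseteq U$.

The class $\psi=\Delta_0\phi$ is killed by \emph{all} minors of size $r+1$. To see this, note that the Koszul map $\Lambda^rV^*\otimes\Lambda^{r+1}V^*\to\Lambda^{r+1}V^*\otimes\Lambda^rV^*$ is an isomorphism, being the raising operator of $\mathfrak{sl}_2$ from weight $-1$ to weight $1$. Hence $\Delta_0$ times any minor of size $r+1$ lies in the ideal generated by the minors on the sets $A_0\cup\{\zeta\}$, and \eqref{cramer} applies.

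\smallskip
\emph{Step 3: we pass to $m$ variables.} Let $(\dd',b)$ be the type of $\Delta_1\cdots\Delta_L\psi$. Apply Lemma \ref{residue} to this class, with $F_a=u_a^{\nu_a}$, and pick $a(i)\in\sigma_i$. The statement for $Y_m$ says that
\[
\psi(\Delta_1\cdots\Delta_L\,w\,z)\ne0,
\]
where $w$ is a polynomial and $z\in H^m\big((\nu_{a(i)}),-\sum\nu_a\big)$ is the residue of $\bigotimes F_{a(i)}$. Extend $u_1,\dots,u_m$ to a basis of $V$. Then $z$ is a weight vector, of weight $\prod F_{a(i)}/\prod F_a$. It is therefore represented by a cocycle $z(u)$ that involves only the $u_a$ and has degree $\le\nu N$ in them. Substituting any linear forms for the $u_a$ gives a cocycle.

The functional $P\mapsto\psi(Pz)$ vanishes on the ideal of minors of size $r+1$. The quotient by this ideal consists of Schur functors of $V$ with at most $r$ rows \cite{DEP}. On any multihomogeneous piece of the quotient, the endomorphisms of $V$ of rank $\le r$ span an ideal of the semisimple algebra spanned by all endomorphisms. This ideal acts nontrivially on each irreducible summand, so it contains the identity. We may thus replace $\Delta_1\cdots\Delta_Lw$ by its image under an endomorphism of rank $\le r$. It follows that
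\[
\Phi(u,v)=\psi\big(\Delta_1(v)\cdots\Delta_L(v)\,w(v)\,z(u)\big)
\]
is a nonzero polynomial in $u\in V^m$ and $v\in V^r$. Here $\Delta_j(v)$ is the minor on $A_j$ with rows $v_1,\dots,v_r$, and $w(v)$ is a suitable monomial in the $v_a(x)$ and $v_a(y_i)$.

Since $\Phi$ has degree $\le\nu N$ in $u$, it vanishes to order at most $\nu N$ along the subspace $\{v_a=u_a\}$. Substitute $v_a=u_a+v'_a$ and expand. For general $u$ and $v'$ we obtain a nonzero term in which the $v'_a$ occur at most $\nu N$ times. In this term, at least $\nu N$ of the minors still have rows $u_1,\dots,u_r$.

Assign a different one of these minors to each factor $v'_c(\zeta)$ coming from $w$. Expanding the minor on $A_j\cup\{\zeta\}$ with rows $u_1,\dots,u_r,v'_c$ gives
\[
\Delta_j(u_1,\dots,u_r)\,v'_c(\zeta)\ \equiv\ \sum_a\pm\,\Delta_j(u_1,\dots,\widehat{u_a},\dots,u_r,v'_c)\,u_a(\zeta)
\]
modulo minors of size $r+1$. We conclude that $\psi(\Delta'_1\cdots\Delta'_L\,w'z(u))\ne0$, where the $\Delta'_j$ are minors and $w'$ involves only the $u_a$.

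So $w'z(u)$ is not a coboundary in the complex $C^\bullet(\dd',b)$ formed from $\langle u_1,\dots,u_m\rangle$. But all $d'_i=d-o(d)$, and at least $N/3$ protected indices have $d'_i=d$. Listed in increasing order, the $d'_i$ therefore satisfy the hypothesis of Lemma \ref{count}. This is a contradiction.
\end{proof}

\section{Residues along general hyperplanes}

Here we prove Proposition \ref{key}. We keep the notation of \S1, and write $H_l=V(\ell_l)$ and $\ell_E=\prod_{l\in E}\ell_l$.

\begin{definition}
A \emph{box} $B=(B_1,\dots,B_k)$ is a tuple of disjoint nonempty subsets of $T$, called its sides. We also write $B$ for their union, and we form unions and sub-boxes side by side. Put $I_B=(\ell_{B_1},\dots,\ell_{B_k})$ and $Y_B=V(I_B)$. A \emph{cell} is a box whose sides have one element each. Densities of sets of cells are taken in $T^k$.

A \emph{word} $G=(e_i)_{i\in I}$ is a family of subsets of $T$. Put
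\[
|G|=\sum|e_i|,\qquad h_G=(\ell_{T\setminus e_i})_{i\in I},\qquad A_G(B)=\{i : e_i\text{ meets every side of }B\}.
\]
Given points $y=(y_i)$, we call $B$ \emph{transverse at $y$} if $y_i\notin H_l$ whenever $J\subseteq B$ is a cell, $i\in A_G(J)$ and $l\in B\setminus J$. Choose an affine chart containing the $y_i$, with coordinates $x$. A \emph{relation on $B$} is a nonzero functional on $\CC[x]$ that vanishes on $I_B$, on $\prod_{i\in A_G(B)}\mathfrak m_{y_i}$, and on all polynomials of degree $\le b+|B|$.
\end{definition}

We start with the geometric input. We use the Cayley-Bacharach theorem in the following form \cite{DGO}, \cite{EGH}. Let $\Gamma\subseteq\PP^k$ be a reduced complete intersection of $k$ forms of total degree $\nu$. If $\Gamma'\subseteq\Gamma$ fails to impose independent conditions on forms of degree $s$, then $\Gamma\setminus\Gamma'$ lies in the zero set of a nonzero form of degree $\nu-k-1-s$.

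\begin{lemma}\label{cb}
Given $C\geq 1$, there is a constant $C'$ with the following property. Suppose that $B$ is transverse at $y$, has sides of size $\ge C'$ and carries a relation, and that $|A_G(J)|\le C$ for all its cells. Then there is a set $T_0\subseteq T$ of size $\le C'$ such that:

\textup{(i)} every sub-box with sides of size $C+\beta$ that avoids $T_0$ has a cell $J$ and an index $i\in A_G(J)$ with $y_i\notin H_l$ for all $l\notin J\cup T_0$;

\textup{(ii)} if $C=1$, then every cell avoiding $T_0$ has such an index, and all these points $y_i$ lie on one $k$-plane.
\end{lemma}

\begin{proof}
By transversality the relation splits as $\chi=\sum_J\chi_J$, where $\chi_J$ vanishes on $I_J$ and on $\prod_{i\in A_G(J)}\mathfrak m_{y_i}$. Each $\ell_l$ with $l\in B\setminus J$ is invertible on the support of $\chi_J$.

Let $\deg g\le s$ and $g\chi_J\ne0$. Suppose that $g\chi_{J'}=0$ for $z$ of the cells $J'$ that differ from $J$ only in a given side. Multiply $g\chi$ by the $|B|-k-z$ forms $\ell_l$ with $l\in B$ lying neither in $J$ nor in these cells. The result is a nonzero multiple of $\chi_J$ that kills all polynomials of degree $\le z-s-\beta-1$. The quotient of $\CC[x]$ by a product of $C$ maximal ideals is spanned in degrees $<C$. Hence $z<s+C+\beta$. Changing one side at a time, we find:
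\[
\text{if }g\chi\ne0,\text{ then }g\chi_J\ne0\text{ for some cell $J$ of any sub-box with sides of size }s+C+\beta .
\]
So the polynomials of degree $\le s$ killing $\chi$ have codimension at most $\binom{C+n}{n}(s+C+\beta)^k$. Fix $s$ so that this is less than $\binom{s+k+1}{k+1}$. These polynomials then cut out a set $Z\subseteq\PP$ of dimension $\le k$ that contains the support of $\chi$.

Now $Z$ is defined over an algebraically closed field of bounded transcendence degree. Outside a bounded set $T_0$, the coefficients of the $\ell_l$ remain algebraically independent over this field. No point of $Z$ lies on $k+1$ of these hyperplanes, which proves (i).

Let $C=1$. Multiplying $\chi$ by $\ell_{B\cap T_0}$, we may assume that $B$ avoids $T_0$. Let $\Pi$ be a component of $Z$ meeting the support of $\chi$, so that $\dim\Pi=k$. Choose $g$ of bounded degree, defined over the same field, vanishing on the other components but not on $\Pi$. Then $g\chi\ne0$ is supported on $\Pi$.

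Fix a cell in the support of $g\chi$, and multiply by the $\ell_l$ with $l\in B$ outside this cell and outside $B_1$. We get a linear dependence, on forms of degree $|B_1|-\beta-2-\deg g$, among at most $|B_1|$ distinct points of a general curve section of $\Pi$. This curve is irreducible. If $\deg\Pi>1$, any line meets it in at most $\deg\Pi$ points. Given one of our points, we can then arrange all but $\deg\Pi$ of the others in pairs not collinear with it. So at most $|B_1|/2+\deg\Pi$ hyperplanes separate it from the others, which is absurd for $|B_1|$ large. Hence $\Pi$ is a $k$-plane.

By the Cayley-Bacharach theorem, the points of $\Pi\cap Y_B$ outside the support of $g\chi$ lie on a hypersurface of $\Pi$ of degree $\beta+\deg g$. After a bounded enlargement of $T_0$, the remaining hyperplanes are general with respect to this hypersurface too. Then (ii) follows.
\end{proof}

Fix a nonzero admissible class $\phi$, and put $W(G,B)=W(Y_B,h_G)$. We call the pair $(G,B)$ \emph{live} if $\phi$ is nonzero on $W(G,B)$. We call it \emph{$C$-regular} if $|B|\le C$ and, for every $\sigma\subseteq\{1,\dots,k\}$, at most $Cd^{k-|\sigma|}$ of the $e_i$ meet all the $B_a$ with $a\in\sigma$.

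We compare the spaces $W(G,B)$ by Serre vanishing on a product, as in \cite{EL2} and \cite{ELY}. Let $U$ be a box and let $A\supseteq A_G(U)$. Let $T'\subseteq T$ contain $U$ and the $e_i$ for $i\in A$, and assume that $|A|$ and $|T'|$ are bounded. On $\PP\times\PP^A$ let $\mathcal I$ be the product of the ideals of the diagonals $x=y_i$. It equals their tensor product, and both $\mathcal I$ and $\OO/\mathcal I$ are flat over $\PP$. Put
\[
\cR_U=R^1\mathrm{pr}_{2*}\big(\mathcal I|_{Y_U\times\PP^A}(b+|U|)\big).
\]
When all $c_i$ are large, the two Leray spectral sequences give
\[
H^1\Big(Y_U,\bigotimes_{i\in A}M_{c_i}(b+|U|)\Big)=H^0\big(\PP^A,\cR_U(\mathbf c)\big).
\]
Since $Y_U$ is a complete intersection of dimension $\ge2$, the stalk of $\cR_U$ at $y$ is
\begin{equation}\label{stalk}
\OO_y[x]\,\big/\,\big(\mathfrak a_A+I_U+\OO_y[x]_{\le b+|U|}\big),\qquad \mathfrak a_A=\prod_{i\in A}\mathfrak p_i,
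\end{equation}
where $\mathfrak p_i$ is generated by the coordinates of $x-y_i$.

Let $B\subseteq U$ be a sub-box. Let $G'$ agree with $G$ outside $A$, and have $e'_i\subseteq T'$ for $i\in A$. Put $\bar h_{G'}=\prod_{i\in A}\ell_{T'\setminus e'_i}(y_i)$. Multiplication by $\bar h_{G'}\,\ell_{U\setminus B}(x)$ maps a twist of $\cR_B$ to $\cR_U$, and we denote the image by $\cW(G',B)$. Multiplication by $\ell_{U\setminus B}(x)$ is compatible with residues. Consider the residue map of $Y_U$ for the word obtained from $G$ by setting $e_i=T'$ for $i\in A$. By Serre vanishing, it carries the twisted sections of $\cW(G',B)$, tensored with the factors outside $A$, onto $W(G',B)$. In particular:
\begin{equation}\label{serre}
\text{if $(G,B)$ is live and }\cW(G,B)\subseteq\sum_j\cW(G_j,B^{j}),\text{ then some $(G_j,B^{j})$ is live.}
\end{equation}
These uses of Serre vanishing are uniform in $d$. All twists are at least $d^{2/3}$, and up to automorphisms of $\CC$ there are only finitely many configurations of bounded size.

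A regular live pair exists. Apply Lemma \ref{residue} with products, drop the factor $F_m$, and write $F_a=\ell_{B_a}$ for $a\le k$. The products of all but $n$ of the $\ell_l$, $l\in T\setminus B$, span the forms of their degree, and the module of twisted sections of $\cR_B$ is generated in bounded degree. Hence some $(G,B)$ is live and $C$-regular, with
\[
|e_i|\le n_0:=n+\nu_1+\dots+\nu_k .
\]
All live pairs below satisfy this bound. By Markov's inequality, for such a word the cells $J$ with $(G,J)$ not $C$-regular have density $O(1/C)$.

The next lemma moves a residue from one box to another at bounded cost.

\begin{lemma}\label{move}
Given $C$, there is a constant $L$ with the following property. Let $B,B'$ be disjoint boxes with $|B|\le C$, and suppose that $|A_G(J)|\le C$ for every cell of $U=B\cup B'$. Let $y$ lie in the support of $\cW(G,B)$, and let $B''\subseteq B'$ be transverse at $y$, with sides of size $\ge L$. Then $B''$ carries a relation. Moreover
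\[
\cW(G,B)_y\ \subseteq\ \sum_{J\subseteq B''}\cW(G',J)_y
\]
for a word $G'$ obtained by adding elements of $B$ to the $e_i$, $i\in A$, with $|G'|\le|G|+L$.
\end{lemma}

\begin{proof}
For a sub-box $Q\subseteq U$, let $\lambda_{G,Q}(f)$ be the image of $\bar h_G\ell_{U\setminus Q}f$ in \eqref{stalk}. This map kills $I_Q$ and the polynomials of degree $\le b+|Q|$. It also kills $\mathfrak a_{A_G(Q)}$, because for every other $i\in A$ the factor of $\bar h_G$ in the variable $y_i$ lies in $\mathfrak p_i+I_Q$.

We replace the sides of $B$ one at a time. Suppose the current box $Q$ still has $Q_a=B_a$. Choose $E\subseteq B''_a$ with $|E|=|A_G(Q)|-b$. Let $Q'$ and $Q^+$ be obtained from $Q$ by replacing $B_a$ with $E$ and with $B_a\cup E$. Define $G'$ by adding $B_a$ to $e_i$ for each $i\in A_G(Q^+)\setminus A_G(Q)$. Then $\bar h_G=v\,\bar h_{G'}$, where $v$ is the product of the $\ell_{B_a}(y_i)$ over these $i$, and $A_{G'}(Q^+)=A_G(Q^+)$.

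Given $f$, write $\ell_Ef=f_0+f_1$ with $\deg f_0<|A_G(Q)|$ and $f_1\in\mathfrak a_{A_G(Q)}$. Then $vf_1\equiv\ell_{B_a}f_2$ modulo $\mathfrak a_{A_G(Q^+)}$ for some $f_2$. Therefore
\[
\lambda_{G,Q}(f)=\lambda_{G',Q^+}(v\ell_Ef)=\lambda_{G',Q^+}(\ell_{B_a}f_2)=\lambda_{G',Q'}(f_2).
\]
The change of word does not affect $A_G$ on boxes avoiding $B_a$, so all sizes stay bounded in terms of $C$. After $k$ steps we get $\cW(G,B)_y\subseteq\cW(G',B'')_y$.

In particular $\lambda_{G',B''}\ne0$. It factors through the finite $\OO_y$-module
\[
\OO_y[x]\big/\big(\mathfrak a_{A_G(B'')}+I_{B''}+\OO_y[x]_{\le b+|B''|}\big),
\]
so Nakayama's lemma provides a relation. Finally, by transversality the $\ell_{B''\setminus J}$ generate the unit ideal modulo $\mathfrak a_{A_G(B'')}$. This gives the sum over cells.
\end{proof}

Call $l\in T$ \emph{popular} if it lies in more than $d^{k-1/2}$ of the $e_i$. There are $O(\sqrt d)$ popular elements. Call a cell $J$ \emph{wasteful} if it has no popular element and, for every $i\in A_G(J)$, the set $e_i\setminus J$ contains an unpopular element.

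\begin{corollary}\label{reach}
Given $C$ and $\eta>0$, there is a constant $L$ such that the following holds for $d\gg0$. Let $(G,B)$ be live and $C$-regular, and let $\mathcal E$ be a set of cells of density $\ge\eta$. Then there is a live pair $(G',J)$ with $J\in\mathcal E$ disjoint from $B$ and $|G'|\le|G|+L$. Here $e'_i\subseteq e_i\cup B$ for all $i$, and $e'_i=e_i$ for all but boundedly many $i$. If the cells of $\mathcal E$ are wasteful, then we can make $|G|-|G'|$ exceed any given constant.
\end{corollary}

\begin{proof}
Discard from $\mathcal E$ the cells that meet $B$ or contain a popular element, and those with $|A_G(B\cup J)|>C_1$. By regularity and Markov's inequality, for a suitable constant $C_1\ge C$ the density stays above $\eta/2$. Let $\bar J$ be the set of unpopular elements of $J\cup\bigcup_{i\in A_G(J)}e_i$.

Take constants $s'\gg s\gg0$, and choose a $k\times s'$ array of independent random elements of $T$. By $k$ applications of Jensen's inequality, as in \cite{Er}, all its cells lie in $\mathcal E$ with probability at least $(\eta/2)^{s'^k}$. For $J\in\mathcal E$ the set $\bar J$ is bounded, and a given element lies in $\bar J'$ for a random cell $J'$ with probability $O(d^{-1/2})$. So there is a box $B'$ with sides of size $s'$ and all cells in $\mathcal E$, in which disjoint cells have disjoint sets $\bar J$.

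Put $U=B\cup B'$ and $A=A_G(U)$, and let $y$ lie in the support of $\cW(G,B)$. Each $y_i$ lies on at most $n$ hyperplanes. In a random sub-box of $B'$ with sides of size $s$, the expected number of failures of transversality is thus $O(s^{k+1}/s')$. Choose a transverse sub-box $B''$ and apply Lemma \ref{move}. Then, for $i\in A$, delete from $e'_i$ every $l$ with $y_i\notin H_l$. This does not change the stalks at $y$, and it leaves $|e'_i|\le n$. Letting $y$ vary and using \eqref{serre}, we obtain the first assertion.

Suppose that the cells are wasteful. Lemma \ref{cb}(i) provides $s/(C_1+\beta)-O(1)$ disjoint cells $J\subseteq B''$, each with an index $i$ as described there. All but $|T_0|$ of them have $\bar J\cap T_0=\emptyset$. For each of these, the unpopular elements of $e_i\setminus J$ were deleted. Since $L$ and the bound on $|T_0|$ do not depend on $s$, the second assertion follows.
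\end{proof}

\begin{lemma}\label{perfect}
There are a constant $C_0$ and a $C_0$-regular live pair $(G,J_0)$, with $J_0$ a cell, such that:

\textup{(i)} for $N-o(N)$ indices $i$ there is a cell $J_i$ with $A_G(J_i)=\{i\}$;

\textup{(ii)} outside a set of cells $J$ of density $o(1)$, every cell of $J_0\cup J$ lies in at most one $e_i$.
\end{lemma}

\begin{proof}
Choose $C_0$ so that a $C_0$-regular live pair exists, and so that for every word at least half of the cells are $C_0$-regular. Take a $C_0$-regular live pair $(G,B)$ with $|G|$ minimal.

The wasteful cells have density $o(1)$. Otherwise, for a large constant $C$, the $C$-regular wasteful cells would have density bounded below. By Corollary \ref{reach} we could move to one of them, lowering $|G|$ by any given constant, and the new pair would be $C$-regular. We could then move to a $C_0$-regular cell at a cost depending only on $C$. This contradicts minimality.

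Thus all but $o(N)$ of the $\binom{|T|}{k}=N-o(N)$ subsets of size $k$ occur as the set of unpopular elements of some $e_i$. Choose one such $i$ for each subset. Since $|I|\le N$, only $o(N)$ indices are not chosen, and their $e_i$ contain $o(N)$ subsets of size $k$ altogether. Hence all but $o(N)$ of these subsets lie in exactly one $e_i$, and (i) holds.

By averaging, (ii) holds for all cells $J_0$ outside a set of density $o(1)$. Move to a $C_0$-regular such cell by Corollary \ref{reach}. This changes boundedly many $e_i$ and adds only elements of $B$, so (i) and (ii) persist.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
For (i), take $(G,J_0)$ as in Lemma \ref{perfect}. If the assertion fails, then the cells $J_i$ with $i$ free have density bounded below. Corollary \ref{reach} gives a live pair $(G',J)$ with $A_{G'}(J)\subseteq\{i\}$ and $i$ free. But $W(G',J)\subseteq\ker\pi_i$, because line bundles on the linear space $Y_J$ have no $H^1$. This is a contradiction.

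For (ii), suppose that $D_1\cdots D_\tau\phi\ne0$, and take $(G,J_0)$ for this class. Let $\mu$ be a large constant depending only on $n,k,\beta$. Choose $\mu$ of the sets $g_j$ independently at random, from those all of whose members have a cell $J_i$, and renumber them $g_1,\dots,g_\mu$. For each selection $\alpha$ of one index from each set, let $B^\alpha$ be the union of the corresponding cells, and put $U^\alpha=J_0\cup B^\alpha$.

The cell of a given member of a random $g_j$ has a distribution bounded by a constant multiple of the uniform one. By Lemma \ref{perfect}(ii) we may therefore assume, for every $\alpha$, that the cells making up $U^\alpha$ are disjoint and that each cell of $U^\alpha$ lies in at most one $e_i$.

Work on $\PP^A$ with $A=\bigcup_\alpha A_G(U^\alpha)$. The sheaves $\cW(G,J_0)\subseteq\cR_{U^\alpha}$ are quotients of a single twist of $\cR_{J_0}$. Let $\mathcal Q$ be the quotient by the sum of their kernels. The composition of any class with the residue map of $(G,J_0)$ factors through the twisted sections of $\mathcal Q$. We claim:
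\[
\text{at each point $y$ of the support of $\mathcal Q$, the points of some $g_j$, $j\le\mu$, lie on a $k$-plane.}
\]
Granting this, $D_1\cdots D_\mu$ kills $\mathcal Q$ once $\kappa$ is large. The required $\kappa$ depends only on $n,k,\beta$, since there are finitely many configurations. Applying this to the class $D_{\mu+1}\cdots D_\tau\phi$, we see that $(G,J_0)$ is not live, a contradiction.

Suppose then that the claim fails at $y$. From any $m+1$ of the $g_j$ we can choose one point each so that the chosen points are linearly independent. So there is a selection $\alpha$ whose indices are divided into many \emph{blocks}, each consisting of $m+1$ independent points. By Lemma \ref{move}, every large sub-box of $B^\alpha$ that is transverse at $y$ carries a relation, and so Lemma \ref{cb}(ii) applies to it.

Call $(J,l)$ an \emph{incidence} if $J\subseteq B^\alpha$ is a cell, $l\in B^\alpha\setminus J$, and $y_i\in H_l$ for some $i\in A_G(J)$. The \emph{pattern} of $(J,l)$ records the positions of its elements within their blocks, and the relative order of these blocks. By Ramsey's theorem we may pass to a large set of blocks on which being an incidence depends only on the pattern. In an incidence, $l$ then belongs to a block used by $J$, since otherwise a point would lie on more than $n$ hyperplanes.

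Suppose that an incidence exists, and choose one for which $J$ uses as many blocks as possible. Take many copies $(J^s,l^s)$ of its pattern on disjoint sets of blocks, and let $B''$ be the union of the $J^s$. The pattern partitions the $k$ sides according to the block used. For any cell of $B''$, the analogous partition refines this one. If the refinement is strict, the cell is in no incidence, by maximality. If it is not, the cell contains every element of $B''$ in the blocks that it uses. Hence $B''$ is transverse. But $J^s\cup\{l^s\}$ avoids $T_0$ for some $s$, and this contradicts Lemma \ref{cb}(ii).

So there are no incidences, and the box on all the remaining blocks is transverse. Some block avoids $T_0$, and by Lemma \ref{cb}(ii) its $m+1$ independent points lie on a $k$-plane. This contradiction proves the claim.
\end{proof}

\section{Vanishing for arithmetically Cohen-Macaulay schemes}

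We now return to the setting of the Introduction. Thus $X$ has dimension $n$ and Cohen-Macaulay coordinate ring $R$. Let $g$ be the largest degree of a minimal generator of the canonical module $\omega_R$. Dualizing over a linear Noether normalization shows that $g\le n+1$.

\begin{theorem}\label{acm}
Fix an integer $b$ and $q\in[0,n-1]$. Put $k=n-q$, $\beta=\max\{0,\,b+g-k-1\}$ and
\[
p_d\ =\ r_d-\binom{d+k}{k}+\binom{\beta+k}{k}-q-1 .
\]
\begin{enumerate}
\item[(i).] If $d\gg0$, then $K_{p,q}(X,b;d)=0$ for $p>p_d$.
\item[(ii).] If $R$ is Gorenstein, $X$ contains a $k$-plane and $b+g\ge k+1$, then $K_{p_d,q}(X,b;d)\neq0$ for $d\gg0$.
\end{enumerate}
\end{theorem}

\noindent For $b\ge0$ we have $\beta\le b+q$, so (i) implies the theorem of the Introduction when $q<n$. When $q=n$, the bound stated there is the projective dimension $r_d-n-1$.

\begin{proof}
Local duality gives
\[
K_{p,q}(X,b;d)^*\ \cong\ K_{p',k+1}\big(\omega_R(-b)^{(d)}\big),\qquad p'=r_d-n-1-p,
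\]
where $(d)$ denotes the Veronese module. The condition $p>p_d$ says that
\[
p'+k+1\le\binom{d+k}{k}-\binom{\beta+k}{k}.
\]

For (i) we follow the reduction of Raicu \cite{Ra}. Write $R$ as a quotient of a polynomial ring $S$. Koszul cohomology over $\Sym R_d$ is a summand of Koszul cohomology over $\Sym S_d$, so we may use the latter. Let $F_\bullet$ be the minimal $S$-free resolution of $\omega_R(-b)$. It suffices to show that $K_{p'-i,k+1+i}(F_i^{(d)})=0$ for all $i\ge0$. For $i>0$ this follows from Lemma \ref{rough}(ii), after adding variables. The module $F_0$ is a sum of modules $S(t)$ with $t\ge-k-1-\beta$. Theorem \ref{main} covers those with $t\le-k-1$. The others follow from the case $t=-k-1$ by the last part of Lemma \ref{rough}(iii).

For (ii), note that $\omega_R(-b)=R(-k-1-\beta)$. The coordinate ring of the $k$-plane is a retract of $R$, so $K_{p',k+1}(k,-k-1-\beta;d)$ is a summand of our group. When $p=p_d$, this summand is dual to $K_{s,0}(k,\beta;d)$ with $s=\binom{\beta+k}{k}-1$, which is nonzero by \eqref{range}.
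\end{proof}

\begin{remark}
Let $X\subseteq\PP^5$ be the Fermat cubic, which serves as an example in \cite{EEL}. Here $g=3$, and $X$ contains planes. So for $b=0$ and $d\gg0$, the rows $q=3$ and $q=2$ end exactly at
\[
p=r_d-d-3\qquad\text{and}\qquad p=r_d-\binom{d+2}{2}-2
\]
respectively.
\end{remark}

\begin{remark}\label{limits}
Theorem 2.1 of \cite{EEL} gives a nonvanishing range on $\PP^n$ for every twist, in terms of the remainder $r$ of $qd+b$ modulo $d-1$. Fix $n$ and $r_0$, and let $d\gg0$. Theorems \ref{acm} and \ref{main} show that its upper bound is exact when $r\le r_0$, and that its lower bound is exact when $r=0$ or $r\ge d-1-r_0$. The other cases correspond to $\beta$ growing with $d$. They are not covered here, because the boxes of \S2 must have bounded size. Characteristic zero is used throughout, starting with the passage from tensor powers to exterior powers.
\end{remark}

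We expect the statement about tensor powers to hold for all twists at once. This would make both bounds of \cite[Theorem 2.1]{EEL} exact in large degree.

\begin{conjecture}
Fix $n$ and $k\ge1$. If $d\gg0$ and $\dd=(d,\dots,d)$ has $p$ entries, then
\[
H^{k+1}(\dd,-k-1-\beta)=0\quad\text{for all }\ 0\le\beta\le d-1\ \text{ and }\ p\le\binom{d+k}{k}-\binom{\beta+k}{k}.
\]
\end{conjecture}

\begin{thebibliography}{ELY}

\bibitem[DGO]{DGO} E. Davis, A. Geramita and F. Orecchia, Gorenstein algebras and the Cayley-Bacharach theorem, \emph{Proc. Amer. Math. Soc.} \textbf{93} (1985), 593--597.

\bibitem[DEP]{DEP} C. De Concini, D. Eisenbud and C. Procesi, Young diagrams and determinantal varieties, \emph{Invent. Math.} \textbf{56} (1980), 129--165.

\bibitem[EEL]{EEL} L. Ein, D. Erman and R. Lazarsfeld, A quick proof of nonvanishing for asymptotic syzygies, \emph{Algebr. Geom.} \textbf{3} (2016), 211--222.

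\bibitem[EL1]{EL1} L. Ein and R. Lazarsfeld, Asymptotic syzygies of algebraic varieties, \emph{Invent. Math.} \textbf{190} (2012), 603--646.

\bibitem[EL2]{EL2} L. Ein and R. Lazarsfeld, The gonality conjecture on syzygies of algebraic curves of large degree, \emph{Publ. Math. IH\'ES} \textbf{122} (2015), 301--313.

\bibitem[ELY]{ELY} L. Ein, R. Lazarsfeld and D. Yang, A vanishing theorem for weight one syzygies, \emph{Algebra Number Theory} \textbf{10} (2016), 1965--1981.

\bibitem[EGH]{EGH} D. Eisenbud, M. Green and J. Harris, Cayley-Bacharach theorems and conjectures, \emph{Bull. Amer. Math. Soc.} \textbf{33} (1996), 295--324.

\bibitem[Er]{Er} P. Erd\H{o}s, On extremal problems of graphs and generalized graphs, \emph{Israel J. Math.} \textbf{2} (1964), 183--190.

\bibitem[Gr]{Gr} M. Green, Koszul cohomology and the geometry of projective varieties, \emph{J. Differential Geom.} \textbf{19} (1984), 125--171.

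\bibitem[Ke]{Ke} M. Kemeny, Linear syzygies of projective space, arXiv:2311.03625.

\bibitem[Pa]{Pa} J. Park, Asymptotic vanishing of syzygies of algebraic varieties, \emph{Comm. Amer. Math. Soc.} \textbf{2} (2022), 133--148.

\bibitem[Ra]{Ra} C. Raicu, Representation stability for syzygies of line bundles on Segre--Veronese varieties, \emph{J. Eur. Math. Soc.} \textbf{18} (2016), 1201--1231.

\end{thebibliography}

\end{document}
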